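\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace,hyperref}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\LOCAL}{$\mathcal{LOCAL}$\xspace}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}

\title{The Locality of Distance-Bounded Network Design Convex Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dinitz and Nazari gave a randomized \LOCAL algorithm that $(1+\epsilon)$-approximates distance-bounded network design convex programs in $O((D/\epsilon)\log n)$ rounds, where $D$ is the length of the longest allowed path. For linear objectives we remove the dependence on $n$. Our deterministic algorithm takes $O((D^2/\epsilon)\log^2\Lambda)$ rounds, where $\Lambda\le\Delta^{O(D)}$ measures the sparsity of the program and $\Delta$ is the maximum degree. For general objectives we achieve $O((D/\epsilon)\log n)$ rounds deterministically, still with polynomial local computation, and prove a matching lower bound.

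One might hope to replace $\log n$ simply by $\log\Lambda$. We show that this is impossible: $\Omega\big((D/\epsilon)(\log\Lambda/\log\log\Lambda)^2\big)$ rounds are necessary, already for covering programs. For those programs we give an algorithm that matches this bound. In particular, the round complexity of weighted fractional set cover in terms of the degree is $\Theta\big(\epsilon^{-1}(\log\Delta/\log\log\Delta)^2\big)$. This improves both the upper and the lower bound of Kuhn, Moscibroda, and Wattenhofer.
\end{abstract}

\section{Introduction}

Many network design problems ask for a cheap subgraph in which prescribed pairs of nodes are joined by short paths. Spanners, distance preservers and shallow-light networks are examples. The best approximation algorithms for such problems often round a convex relaxation, and the rounding needs almost no communication. Their distributed running time is therefore the time needed to solve the relaxation.

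Dinitz and Nazari~\cite{DN17} identified a class of convex programs that contains these relaxations. Their main theorem is that, with high probability, any program in the class can be $(1+\epsilon)$-approximated in $O((D/\epsilon)\log n)$ rounds of the \LOCAL model, without heavy local computation. This leaves three questions. Is randomness needed? Is the bound optimal? And does the running time have to grow with the size of the network, or can it depend only on local parameters such as the degree? We answer all three.

\subsection{Our Results}

We are given a graph $G=(V,E)$ with $n$ nodes and a set $\cS\subseteq V\times V$ of demands. Each demand $d$ has a nonempty set $\cP_d$ of allowed paths between its endpoints, each with at most $D$ edges. The \emph{distance-bounded network design convex program} is
\begin{align*}
\min\quad & g(x)\\
\text{s.t.}\quad &\textstyle\sum_{P\in\cP_d:\,e\in P}f_P\le x_e &&\forall d\in\cS,\ e\in E\\
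&\textstyle\sum_{P\in\cP_d}f_P\ge1&&\forall d\in\cS\\
&x,f\ge0 .
\end{align*}
The admissible objectives $g$ are described in Section~\ref{sec:prelim}. They include $p$-norms, the maximum degree, and \emph{linear} objectives $\sum_ec_ex_e$ with $c\ge0$.

For a linear objective, let $E_d$ be the set of positive-cost edges on the allowed paths of $d$, and let $\cS_e=\{d:e\in E_d\}$. The program has \emph{sparsity} $\Lambda$ if all the sets $E_d$ and $\cS_e$ have size at most $\Lambda$. In a graph of maximum degree $\Delta\ge2$ we can always take $\Lambda=\Delta^{O(D)}$. We call the program a \emph{covering program} if every allowed path has at most one edge of positive cost. Covering programs are weighted fractional set cover problems, and every such problem arises with $D=3$.

\subsubsection{Solving convex programs}

\begin{theorem}\label{thm:upper}
For every $0<\epsilon\le1$, a distance-bounded network design convex program can be $(1+\epsilon)$-approximated deterministically in the \LOCAL model in
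\begin{itemize}
\item[(a)] $O\big(\frac D\epsilon\log n\big)$ rounds, for every admissible objective;
\item[(b)] $O\big(\frac{D^2}\epsilon\log^2\Lambda\big)$ rounds, if the objective is linear;
\item[(c)] $O\big(\frac D\epsilon\big(\frac{\log\Lambda}{\log\log\Lambda}\big)^2\big)$ rounds, if it is a covering program.
\end{itemize}
Local computation is polynomial in the input size and $1/\epsilon$. In (a) this assumes, as in~\cite{DN17}, that such programs can be solved sequentially in polynomial time. In (b) and (c) it assumes only that a cheapest allowed path can be found in polynomial time.
\end{theorem}

The bounds in (b) and (c) depend neither on $n$ nor on the costs. For example, the LP relaxation of \textsc{Directed $k$-Spanner} used in~\cite{DN17} can be approximated in $O(k^4\epsilon^{-1}\log^2\Delta)$ rounds, even with arbitrary edge costs. For fixed stretch and bounded degree this is $O(1/\epsilon)$.

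Part (a) derandomizes the padded decompositions of~\cite{DN17}. Parts (b) and (c) use no decomposition. In (b), every edge repeatedly posts prices and a capacity, and every demand buys a cheapest flow subject to a budget. The prices collect enough revenue to pay for the solution, and their averages are almost dual feasible.

\subsubsection{Lower bounds}

\begin{theorem}\label{thm:lower}
Let $D\ge3$. Consider \LOCAL algorithms, possibly randomized and with unbounded computation, that output a $(1+\epsilon)$-approximation with probability at least $1-1/n$.
\begin{itemize}
\item[(a)] If $\epsilon\le1/12$, $D/\epsilon\le n^{1/3}$ and $n$ is sufficiently large, then $\Omega\big(\frac D\epsilon\log n\big)$ rounds are necessary, even for linear objectives with costs in $\{0,1\}$.
\item[(b)] If $\epsilon\le1$, $\Lambda$ is sufficiently large and $n\ge n_0(D,\epsilon,\Lambda)$, then $\Omega\big(\frac D\epsilon\big(\frac{\log\Lambda}{\log\log\Lambda}\big)^2\big)$ rounds are necessary, even for covering programs with sparsity and maximum degree at most $\Lambda$.
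\end{itemize}
\end{theorem}

Thus parts (a) and (c) of Theorem~\ref{thm:upper} are optimal in all their parameters. Part (b) is optimal up to a factor $O(D(\log\log\Lambda)^2)$, which we have not been able to remove. Some restriction on the objective is necessary in (b), because the maximum degree objective needs $\Omega(\log n)$ rounds even in bounded-degree graphs (Remark~\ref{rem:max}).

\subsection{Related Work}

The algorithm of~\cite{DN17} extends one of Dinitz and Krauthgamer~\cite{DK11} for $2$-spanners. It is known that a randomized local algorithm for an LP can be replaced by its expectation~\cite{KMW16,BCC25}. This gives the round bound of Theorem~\ref{thm:upper}(a), but by enumerating all random choices. What is new in (a) is that local computation stays polynomial.

For fractional set cover, Kuhn, Moscibroda, and Wattenhofer gave an $O(\epsilon^{-4}\log^2\Lambda)$-round algorithm~\cite{KMW06} and an $\Omega(\log\Lambda/\log\log\Lambda)$ lower bound~\cite{KMW16}. For constant $\epsilon$ these were, to our knowledge, the best bounds in terms of $\Lambda$ alone. Faster algorithms are known when each element lies in few sets~\cite{LOW24}.

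Parallel solvers for packing and covering LPs long needed $\tilde O(\epsilon^{-2})$ iterations~\cite{MRWZ16}. Very recently Diakonikolas and Kornowski~\cite{DK26} achieved $O(\epsilon^{-1}\log n\log(mn/\epsilon))$ matrix-vector products for $m\times n$ matrices, and proved an $\Omega(\epsilon^{-1}\log(1/\epsilon))$ lower bound in that oracle model. Bernstein, Gupta, and Wang~\cite{BGW26} solve mixed packing-covering LPs in $\mathrm{poly}(\log(mn)/\epsilon)$ rounds with small messages. These upper bounds grow with the size of the instance. Also, network design programs are in general not packing or covering LPs of polynomial size.

For \emph{integral} problems, Chang and Li~\cite{CL23} proved $\Omega(\epsilon^{-1}\log n)$ lower bounds for packing and covering. Fleming, Hopkins, and Yoshida~\cite{FHY26} proved $\Omega(\log n)$ lower bounds for dominating set and directed $3$-spanner. Such bounds, on graphs of bounded degree, cannot extend to the relaxations, by Theorem~\ref{thm:upper}(b).

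\section{Preliminaries and Notation}\label{sec:prelim}

In the \LOCAL model, nodes exchange messages of unbounded size with their neighbors in synchronous rounds. Communication and distances ignore edge directions, and $B(u,r)$ is the ball of radius $r$ around $u$. Nodes have distinct identifiers from a known range of size $n^{O(1)}$. They know $D$, $\epsilon$, and whichever of $n$ and $\Lambda$ appears in the running time. The first endpoint of a demand knows its allowed paths. The endpoints of an edge $e$ know its cost and must output $x_e$.

We call $x\ge0$ \emph{feasible} if every demand can route one unit of flow on its allowed paths within the capacities $x$. The feasible set is convex and upward closed. We fix an optimal solution $(x^*,f^*)$ in which each demand routes exactly one unit, and write $\OPT=g(x^*)$.

For $C\subseteq V$, let $x^C$ agree with $x$ on the edges inside $C$ and be zero elsewhere. Following~\cite{DN17}, we require $g$ to be convex, nondecreasing and \emph{partitionable}. The last condition means that for each partition $C_1,\dots,C_j$ of $V$ there is a nondecreasing $h$ with $g(x)=h(g(x^{C_1}),\dots,g(x^{C_j}))$ whenever $x$ vanishes on the edges between clusters. We call $g$ \emph{admissible} if in addition $g(tx)=tg(x)$ for all $t\ge0$.\footnote{Homogeneity is implicit in~\cite{DN17}. The averaging step there uses $g(\sum_ix^i)\le\sum_ig(x^i)$, which is equivalent to it for convex $g$ with $g(0)=0$. Without homogeneity, our proof of Theorem~\ref{thm:upper}(a) gives a feasible $x$ with $g(x/(1+\epsilon))\le\OPT$.}

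Since $\Lambda$ is only an upper bound, we may assume that it exceeds a large absolute constant. We write $L=\ln\Lambda$.

\section{Padded decompositions with small support}\label{sec:padded}

We use ball carving with geometrically distributed radii, as in~\cite{Bar96,DN17}. The point is that $5$-wise independence suffices. The moment argument is of the kind used for min-wise hashing~\cite{Ind01}.

\begin{lemma}\label{lem:padded}
For $0<\lambda<1$ there are a radius $R=O((D/\lambda)\log n)$ and a list of $\mathrm{poly}(n/\lambda)$ partitions of $V$ with the following properties. Every cluster lies in a ball of radius $R$. Every node can compute its cluster in each partition from its radius-$3R$ neighborhood in polynomial time. For each $u$, the ball $B(u,D)$ lies inside a cluster in at least a $1-\lambda$ fraction of the partitions.
\end{lemma}

\begin{proof}
Let $\sigma=\lceil31D/\lambda\rceil$, $H=\lceil\log_2n\rceil$ and $R=\sigma(H+1)$. Put $\omega_r=2^{H-\lfloor r/\sigma\rfloor}$ for integers $0\le r<R$, and $\omega_r=0$ for $r\ge R$. Form a table with $\omega_r$ copies of $(a,r)$ for every possible identifier $a$ and every $r$. Pad it with blanks to a prime length $q=\mathrm{poly}(n/\lambda)$, and index it by $\mathbb F_q$. An entry $(a,r)$ stands for the ball $B(a,r)$. Blanks and unused identifiers stand for the empty set.

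Each polynomial $\chi$ of degree at most $4$ over $\mathbb F_q$ defines a partition. A node joins cluster $i$ for the least $i\in\{0,\dots,q-1\}$ such that entry $\chi(i)$ contains it. If there is no such $i$, it forms a singleton. The first two properties are immediate.

Fix $u$. An entry \emph{hits} if it meets $B(u,D)$, and it \emph{cuts} if it hits but does not contain $B(u,D)$. Let $N_h$ and $N_c$ count these entries. Those centered at $u$ show that $N_h\ge\sigma n$. For a node $a$, let $r_0=\max(0,\mathrm{dist}(a,u)-D)$. An entry $(a,r)$ hits exactly when $r\ge r_0$, and it can cut only when $r<r_0+2D$. So at most $2D\omega_{r_0}$ entries centered at $a$ cut. If $\omega_{r_0}\ge2$, then at least $\sigma\omega_{r_0}/2$ of them hit. Hence
\[
N_c\le(4D/\sigma)N_h+2Dn\le(6D/\sigma)N_h .
\]

Choose $\chi$ uniformly, so that its values are uniform and $5$-wise independent, and let $p=N_h/q$. The ball $B(u,D)$ lies in a cluster unless there is no hit or the first hit cuts. By Chebyshev's inequality, there is no hit with probability at most $1/N_h\le1/\sigma$.

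Conditioned on $\chi(i)$, the number of hits before $i$ is a sum of $4$-wise independent indicators with mean $\mu=ip$. Its fourth central moment is at most $\mu+3\mu^2$, so it is zero with probability at most $\min(1,4/\mu^2)$. These bounds sum over $i\ge0$ to at most $1+4/p\le5/p$. The total failure probability is thus at most $1/\sigma+(N_c/q)(5/p)\le31D/\sigma\le\lambda$.
\end{proof}

\section{Distributed convex programming}\label{sec:algorithms}

\subsection{General objectives}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(a)]
We combine local solutions as in~\cite{DN17}. Apply Lemma~\ref{lem:padded} with $\lambda=\epsilon/(1+\epsilon)$. For each partition $\chi$ and each of its clusters $C$, solve the program on the subgraph induced by $C$, keeping only the demands $(u,v)$ with $B(u,D)\subseteq C$. All of this is done in parallel in $O(R)$ rounds. Let $x_C$ be the optimum found for $C$, and let $x_\chi=\sum_Cx_C$.

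Since $(x^*)^C$ is feasible for the program of $C$, we have $g(x_C)\le g((x^*)^C)$. Partitionability and monotonicity then give $g(x_\chi)\le g(\sum_C(x^*)^C)\le\OPT$. The average $\bar x$ of the vectors $x_\chi$ has $g(\bar x)\le\OPT$ by convexity. It supports a flow of value $1-\lambda=1/(1+\epsilon)$ for every demand. We output $(1+\epsilon)\bar x$.
\end{proof}

\subsection{Linear objectives}\label{sec:linear}

A demand $d$ and an edge $e\in E_d$ can exchange messages in $O(D)$ rounds, so we describe the algorithms in terms of such exchanges.

\paragraph{Preprocessing.}
Set $x_e=1$ on all zero-cost edges, drop the demands that this satisfies, and identify each path with its set of positive-cost edges. Let $\gamma_d>0$ be the cost of a cheapest allowed path of $d$. Delete every edge with $c_e>\sum_{d\in\cS_e}\gamma_d$, together with the paths through it. No cheapest path is deleted. The optimum does not use such an edge either: rerouting all flow through $e$ onto cheapest paths costs at most $x_e\sum_{d\in\cS_e}\gamma_d$ and saves $x_ec_e$. From now on we consider only edges on the remaining paths. Since $\gamma_d\le\sum_{e\in E_d}c_ex_e^*$, we have
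\begin{equation}\label{eq:pre}
\sum_d\gamma_d\le\Lambda\,\OPT,\qquad\sum_ec_e\le\Lambda^2\,\OPT .
\end{equation}

\paragraph{The algorithm.}
Each edge $e$ keeps a capacity $s_e$, an offset $z_e$, and a probability vector $(w_{de})_{d\in\cS_e}$. Each demand keeps a budget $\alpha_d$, which is the penalty it pays per unit of unrouted flow. In one iteration, demand $d$ solves
\begin{equation}\label{eq:demand}
\begin{aligned}
\min\quad&\alpha_dr_d+\sum_{e\in E_d}c_e\int_0^{y_{de}}w_{de}\exp(y/s_e-z_e)\,dy\\
\text{s.t.}\quad&r_d+\sum_{P\in\cP_d}f_P=1,\qquad y_{de}:=\sum_{P\in\cP_d:\,e\in P}f_P\le s_e\quad\forall e\in E_d,\qquad f,r_d\ge0 .
\end{aligned}
\end{equation}
Let $c_e\nu_{de}\ge0$ be the Lagrange multiplier of the constraint $y_{de}\le s_e$, so that $\nu_{de}>0$ only if $y_{de}=s_e$. When $s_e=1$ this constraint is redundant, and we take $\nu_{de}=0$. Define
\[
p_{de}=w_{de}\exp(y_{de}/s_e-z_e),\qquad q_{de}=p_{de}+\nu_{de}.
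\]
If $\pi_d$ is the multiplier of the equality constraint, the optimality conditions give
\begin{equation}\label{eq:kkt}
\pi_d\le\alpha_d,\qquad \pi_d\le\sum_{e\in P}c_eq_{de}\quad\forall P\in\cP_d,\qquad \pi_d=\alpha_dr_d+\sum_{e\in E_d}c_eq_{de}y_{de}.
\end{equation}

Algorithm~\ref{alg:linear} gives the updates. For fixed capacities they are a variant of the exponential method of multipliers~\cite{TB93,WB14}. The doubling of capacities and budgets is what turns this into a fast multiplicative approximation. A superscript $t$ denotes a value in iteration $t$.

\begin{algorithm}[ht]
\caption{Posted prices for linear objectives.}\label{alg:linear}
Let $\ell=\lceil2\log_2\Lambda\rceil$ and $W=2D\ell$. Every demand sets $R_d=0$.\\
Every edge sets $s_e=2^{-\ell}$ and starts an \emph{epoch} by setting $z_e=0$ and $w_{de}=1/|\cS_e|$.\\
\For{$t=1,\dots,T$}{
Every demand sets $\alpha_d=(\gamma_d/\Lambda)2^{\lfloor R_d/W\rfloor}$, solves \eqref{eq:demand}, and adds $r_d$ to $R_d$.\\
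Every edge computes $Z_e=\sum_dp_{de}$ and sets $w_{de}\leftarrow p_{de}/Z_e$ and $z_e\leftarrow z_e+(Z_e-1)/2$.\\
If the total of $\sum_d\nu_{de}$ over the current epoch of $e$ has reached $2L$, then $e$ doubles $s_e$ and starts a new epoch. We then call iteration $t$ \emph{closing} for $e$.
}
\end{algorithm}

The first lemma says that an edge collects enough revenue to pay for its heaviest user, although its prices sum to only about $1$ per iteration.

\begin{lemma}\label{lem:edge}
Every edge $e$ has at most $\ell$ closing iterations. In all its other iterations, $q^t_{de}\le3+2L$ for every $d$. Moreover,
\begin{align}
\sum_{t\text{ not closing for }e}\ \sum_dq^t_{de}&\le T+2(\ell+1)(L+1),\label{eq:prices}\\
\sum_t\sum_dq^t_{de}y^t_{de}&\ge\max_d\sum_ty^t_{de}-L/\Lambda^2.\label{eq:revenue}
\end{align}
\end{lemma}

\begin{proof}
We omit the index $e$. An epoch with $s=1$ never closes, so there are at most $\ell$ closing iterations.

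Consider one epoch, of length $\tau$, and put $v_d=y_d/s\in[0,1]$. If $z\in[0,1]$, then $\exp(-z)\le Z\le\exp(1-z)$, and so $-z\le Z-1\le2(1-z)$. By induction $z$ stays in $[0,1]$, and $Z<3$. The update of $z$ telescopes to $\sum_tZ^t\le\tau+2$. The multipliers $\nu$ of the non-closing iterations of the epoch total less than $2L$. This proves the bound on $q_d^t$ and, after summing over epochs, \eqref{eq:prices}.

For the revenue, note that $v_d^t=z^t+\ln Z^t+\ln(w_d^{t+1}/w_d^t)$, where $t+1$ refers to the value before any reset. Summing over the epoch gives
\[
\max_d\sum_tv_d^t\le\sum_t(z^t+\ln Z^t)+L .
\]
Since $p^t_d=Z^tw_d^{t+1}$ and relative entropy is nonnegative, the same identity gives
\[
\sum_dp_d^tv_d^t\ge Z^t(z^t+\ln Z^t).
\]
Now $(Z^t-1)z^t=(z^{t+1})^2-(z^t)^2-(Z^t-1)^2/4$, and $(Z-1)\ln Z\ge(Z-1)^2/4$ for $0<Z\le4$. The epoch starts with $z=0$, so
\[
\sum_t\sum_dp_d^tv_d^t-\max_d\sum_tv_d^t\ \ge\ \sum_t(Z^t-1)(z^t+\ln Z^t)-L\ \ge\ -L .
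\]
Thus, in an epoch of capacity $s$, the revenue $\sum_{t,d}p^t_dy^t_d$ falls short of $\max_d\sum_ty_d^t$ by at most $sL$. If the epoch closes, the multipliers bring in a further $\sum_{t,d}\nu_d^ty_d^t=s\sum_{t,d}\nu_d^t\ge2sL$. This covers the shortfall of the next epoch. Only the shortfall $2^{-\ell}L\le L/\Lambda^2$ of the first epoch remains, which proves \eqref{eq:revenue}.
\end{proof}

The second lemma says that a demand leaves little flow unrouted, and that its penalties are large compared with its final budget $\alpha_d^{T+1}$.

\begin{lemma}\label{lem:demand}
Let $R=W(\ell+2)+D\ell+1$. Every demand $d$ satisfies
\[
\sum_tr_d^t\le R\qquad\text{and}\qquad\sum_t\alpha_d^tr_d^t\ge D\ell\,(\alpha_d^{T+1}-\alpha_d^1).
\]
\end{lemma}

\begin{proof}
Once $R_d\ge W(\ell+2)$, we have $\alpha_d\ge4\Lambda\gamma_d>(3+2L)\gamma_d$. Fix a cheapest path of $d$. At most $D\ell$ iterations are closing for one of its edges. In every other iteration from then on, \eqref{eq:kkt} and Lemma~\ref{lem:edge} give $\pi_d\le(3+2L)\gamma_d<\alpha_d$. So $r_d=0$ by complementary slackness. This proves the first claim.

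Let $\alpha(\rho)=\alpha_d^12^{\lfloor\rho/W\rfloor}$. One iteration increases $R_d$ by at most $1\le W$, so it at most doubles $\alpha(R_d)$. For the final value of $R_d$ we therefore get $\sum_t\alpha_d^tr_d^t\ge\frac12\int_0^{R_d}\alpha(\rho)\,d\rho\ge\frac W2(\alpha_d^{T+1}-\alpha_d^1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(b)]
\textbf{Feasibility:} Let $X_e=\max_d\sum_ty_{de}^t$. By Lemma~\ref{lem:demand}, the flows of any demand add up to a flow of value at least $T-R$ within the capacities $X$. So the output $x=X/(T-R)$ is feasible.

\textbf{Cost:} Fix $P\in\cP_d$. In the at most $D\ell$ iterations that are closing for an edge of $P$, use the first inequality of \eqref{eq:kkt}. In the others, use the second. As $q\ge0$,
\[
\sum_t\pi_d^t\le D\ell\,\alpha_d^{T+1}+\sum_{e\in P}c_e\sum_{t\text{ not closing for }e}q_{de}^t .
\]
Multiply by $f_P^*$, sum over $P$ and $d$, and apply \eqref{eq:prices}:
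\[
\sum_{d,t}\pi_d^t\le D\ell\sum_d\alpha_d^{T+1}+\big(T+2(\ell+1)(L+1)\big)\OPT .
\]
On the other hand, the equality in \eqref{eq:kkt}, Lemma~\ref{lem:demand}, \eqref{eq:revenue} and \eqref{eq:pre} give
\[
\sum_{d,t}\pi_d^t\ge D\ell\sum_d\alpha_d^{T+1}-D\ell\,\OPT+\sum_ec_eX_e-L\,\OPT .
\]
The final budgets cancel. Hence $\sum_ec_eX_e\le(T+C)\OPT$, where $C=2(\ell+1)(L+1)+D\ell+L$. The ratio $(T+C)/(T-R)$ is at most $1+\epsilon$ for $T=\lceil(C+2R)/\epsilon\rceil$.

\textbf{Time complexity:} There are $T=O(DL^2/\epsilon)$ iterations, of $O(D)$ rounds each.

For the local computation, replace the integrand of \eqref{eq:demand} by a nonnegative, nondecreasing rational step function within $1/(T\Lambda^3)$ of it. Then \eqref{eq:demand} becomes an LP whose dual is separated by a cheapest-path computation. Conditions \eqref{eq:kkt} hold with each $q_{de}$ perturbed by at most $1/(T\Lambda^3)$. This changes \eqref{eq:prices} and \eqref{eq:revenue} by at most $\Lambda^{-2}$, and so increases $C$ by at most $2$. The numbers $w_{de}$ and $z_e$ are still defined exactly from the earlier rational values $y^t_{de}$. They can be evaluated to the required precision in polynomial time.
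\end{proof}

\subsection{Covering programs}\label{sec:cover}

After preprocessing, a covering program asks to minimize $\sum_ec_ex_e$ subject to $\sum_{e\in E_d}x_e\ge1$ for all $d$. Each demand now needs only one price $y_d$. We save a factor $(\log L)^2$ by letting prices rise slowly, while overloaded edges react quickly. Set
\[
K=L^{1/4},\qquad\lambda=\frac1{36K^2},\qquad\delta=\frac1{\Lambda^2},\qquad m=1+\Big\lceil\log_{K/2}\frac1{\lambda\delta}\Big\rceil,\qquad\eta=\frac{\ln K}m .
\]
Then $1/\eta=\Theta(L/\log^2L)$. Since $\Lambda$ is large, $K\ge4$ and $\eta\le1/2$.

The \emph{load} of $e$ is $l_e^t=\frac1{c_e}\sum_{d\in\cS_e}y_d^t$, and its cumulative excess is $\Gamma_e^t=\sum_{i=1}^t(l_e^i-1)$. We call $e$ \emph{overloaded} at time $t$ if $l_e^t\ge K$. In Algorithm~\ref{alg:cover}, the slow part $\xi$ of the solution follows the optimistic multiplicative update of~\cite{RS13}. The fast part $z$ is active only during overloads.

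\begin{algorithm}[ht]
\caption{Two-speed updates for covering programs.}\label{alg:cover}
Set $y_d^0=\gamma_d/\Lambda$ and $z_e^0=0$.\\
\For{$t=1,\dots,T$}{
$\xi_e^t=\delta\exp\big(\lambda(\Gamma_e^{t-1}+l_e^{t-1}-1)\big)$.\\
$z_e^t=\max(\lambda\delta,\,Kz_e^{t-1}/2)$ if $e$ is overloaded at time $t-1$, and $z_e^t=0$ otherwise.\\
$x_e^t=\xi_e^t+z_e^t$, \quad $a_d^t=\sum_{e\in E_d}x_e^t$, \quad $y_d^t=y_d^{t-1}\exp\big(\eta(1-a_d^t)\big)$.
}
\end{algorithm}

\begin{lemma}\label{lem:load}
At all times, $l_e^t\le K^2$ and $\Gamma_e^t\le O(L^{3/2})$.
\end{lemma}

\begin{proof}
We have $l_e^0\le1$. In one iteration the load grows by a factor of at most $\exp(\eta)$, and it does not grow if $x_e^t\ge1$. Suppose that a run of overloaded times starts at $t_0$. While it lasts, $z_e^{t_0+i}=\lambda\delta(K/2)^{i-1}$, which is at least $1$ for $i\ge m$. So the load never exceeds $K\exp(\eta m)=K^2$.

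Let $A=1+\eta^{-1}\ln K^2$. If $\xi_e^t\ge A$, then $l_e^t\le K^2\exp(\eta(1-A))=1$, so $\Gamma_e$ does not increase. Otherwise $\Gamma_e^{t-1}\le1+\lambda^{-1}\ln(A/\delta)$. By induction, $\Gamma_e^t\le K^2+\lambda^{-1}\ln(A/\delta)=O(L^{3/2})$.
\end{proof}

We measure the movement of the prices by $\psi_d^t=(y_d^t-y_d^{t-1})^2/y_d^{t-1}$, with $\psi_d^0=0$. Let $\Psi=\sum_{t,d}\psi_d^t$.

\begin{lemma}\label{lem:profit}
$\sum_{t,e}c_ex_e^t(l_e^t-1)\ge-\OPT/\lambda-\Psi/(4\eta)$.
\end{lemma}

\begin{proof}
Fix $e$, omit it from the notation, and let $\phi^t=l^t-l^{t-1}$. For the slow part, put $\Phi^t=\delta\exp(\lambda\Gamma^t)$. Then
\begin{align*}
\Phi^{t-1}&=\xi^t\exp(-\lambda(l^{t-1}-1))\ge\xi^t\big(1-\lambda(l^{t-1}-1)\big),\\
\Phi^t&=\xi^t\exp(\lambda\phi^t)\le\xi^t\big(1+\lambda\phi^t+(\lambda\phi^t)^2\big),
\end{align*}
where the second line uses $|\lambda\phi^t|\le1$. Subtracting and telescoping gives $\sum_t\xi^t(l^t-1)\ge-\delta/\lambda-\lambda\sum_t\xi^t(\phi^t)^2$.

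For the fast part, consider a maximal interval of times with $z^t>0$. At each of its times except the last, $e$ is overloaded, so $l^t-1\ge K/2$. If the interval has at least two times, its last two terms $z^t(l^t-1)$ have a nonnegative sum, and so do all its terms together. If it has a single time $t$, then $z^t=\lambda\delta$. Its term is negative only if $l^t<1$, and then $|\phi^t|\ge1$. Hence $\sum_tz^t(l^t-1)\ge-\lambda\delta\sum_t(\phi^t)^2$.

By Cauchy--Schwarz and Lemma~\ref{lem:load}, $c_e(\phi_e^t)^2\le K^2\sum_{d\in\cS_e}\psi_d^t$. Put $b_d^t=\sum_{e\in E_d}\xi_e^t$. Summing the two parts over $e$ and using \eqref{eq:pre}, we obtain
\begin{equation}\label{eq:profit}
\sum_{t,e}c_ex_e^t(l_e^t-1)\ge-\OPT/\lambda-\lambda K^2\sum_{t,d}(b_d^t+1)\psi_d^t .
\end{equation}

We claim that $b_d^t\psi_d^t\le(4/\eta)(\psi_d^t+\psi_d^{t-1})$. This is clear unless $b_d^t>4/\eta$. In that case $t\ge2$, since $b_d^1\le1$. We have $\xi_e^t/\xi_e^{t-1}\le\exp(2\lambda K^2)\le2$, so $a_d^{t-1}\ge b_d^t/2$. Therefore $v:=\eta(a_d^{t-1}-1)\ge\eta b_d^t/4>1$. Also $\psi_d^t\le y_d^{t-1}$, because $y_d^t\le2y_d^{t-1}$. Thus
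\[
b_d^t\psi_d^t\le\frac4\eta\,y_d^{t-2}\,v\exp(-v)\le\frac4\eta\,y_d^{t-2}\big(1-\exp(-v)\big)^2=\frac4\eta\,\psi_d^{t-1},
\]
using $v\exp(-v)\le\exp(-1)\le(1-\exp(-1))^2$. By the claim, the sum on the right of \eqref{eq:profit} is at most $9\Psi/\eta$. Since $\lambda K^2=1/36$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}(c)]
\textbf{Feasibility:} Lemma~\ref{lem:load}, applied to the cheapest edge of $E_d$, gives $y_d^T\le K^2\gamma_d$. Hence $\sum_ta_d^t\ge T-R$, where $R=\eta^{-1}\ln(K^2\Lambda)=\Theta(L^2/\log^2L)$. So the output $\sum_tx^t/(T-R)$ is feasible.

\textbf{Cost:} For $0<r\le2$ we have $r\ln r\ge r-1+(r-1)^2/4$. With $r=y_d^t/y_d^{t-1}$ this reads
\[
\eta\,y_d^t(a_d^t-1)\le y_d^{t-1}-y_d^t-\psi_d^t/4 .
\]
Since $\sum_ec_ex_e^tl_e^t=\sum_dy_d^ta_d^t$, we have
\[
\sum_ec_ex_e^t=\sum_dy_d^t+\sum_dy_d^t(a_d^t-1)-\sum_ec_ex_e^t(l_e^t-1).
\]
Sum this over $t$. As $\sum_dy_d^t\le\sum_ec_ex_e^*l_e^t$, the first term contributes at most $(T+\max_e\Gamma_e^T)\OPT$. The second contributes at most $\OPT/\eta-\Psi/(4\eta)$. By Lemma~\ref{lem:profit}, the third contributes at most $\OPT/\lambda+\Psi/(4\eta)$. The total is at most $(T+O(L^{3/2}))\OPT$.

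\textbf{Time complexity:} It follows that $T=O(R/\epsilon)$ iterations, of $O(D)$ rounds each, give ratio $1+\epsilon$. The proofs use only that overloaded edges have load at least $K-1$ and that the others have load below $K$. So the overload test can be made approximately. Given its outcomes, the recurrence for $(\ln y,\Gamma)$ has Lipschitz constant $\mathrm{poly}(\Lambda)$ in the range given by Lemma~\ref{lem:load}. Polynomially many bits of precision therefore suffice.
\end{proof}

\section{Lower bounds}\label{sec:lower}

Both lower bounds use the standard fact that the expected output of a local algorithm cannot distinguish isomorphic neighborhoods~\cite{KMW16}. Isomorphisms must preserve costs, demands and allowed paths. We pad instances with isolated nodes so that they have exactly $n$ nodes.

\begin{lemma}\label{lem:average}
Suppose that a $T$-round algorithm $(1+\epsilon)$-approximates an instance with a linear objective, with probability at least $1-1/n$. Let $W\ge\OPT$ be positive and satisfy $\epsilon n>3+\sum_ec_e/W$. Then there is a feasible $\bar x$ of cost less than $(1+2\epsilon)W$ that takes equal values on edges whose radius-$(T+D)$ neighborhoods are isomorphic.
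\end{lemma}

\begin{proof}
Assign identifiers and port numbers uniformly at random, truncate the output $x$ to $[0,1]$, and let $\bar x=\mathbb E[x]/(1-1/n)$. The distribution of $x_e$ depends only on the stated neighborhood. The vector $\bar x$ dominates $\mathbb E[x\mid\text{success}]$, so it is feasible. Its cost is at most $((1+\epsilon)W+\frac1n\sum_ec_e)/(1-1/n)<(1+2\epsilon)W$.
\end{proof}

\subsection{Dependence on the number of nodes}

We hide a global solution among many local ones that look the same from nearby.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Let $s=\lfloor1/(12\epsilon)\rfloor$ and let $r\ge6$ be an integer. Take a cubic graph with girth greater than $4r+1$ and $2^{O(r)}$ vertices~\cite{ES63}. Replace each edge by a path of $s$ edges, and call the result $H$. If $H$ has $W$ vertices, then it has $\frac{3s}{3s-1}W$ edges. Each vertex $a$ of $H$ serves as a \emph{label}, whose domain is the ball $B_H(a,2rs)$. This ball induces a tree. There is one more label $*$, whose domain is all of $H$.

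The network has a node $v$ for each vertex of $H$. For each label $a$ whose domain contains $v$, it has a node $v_a$ and an edge $vv_a$ of cost $1$. For each edge $uv$ of $H$ and each label $a$ whose domain contains both ends, we join $u_a$ to $v_a$ by a new zero-cost path of $D-2$ edges. Each edge $uv$ of $H$ is a demand, with allowed paths $u,u_a,\dots,v_a,v$. Using only the label $*$ shows that $\OPT\le W$.

The network has $O(DW^2)=Ds^22^{O(r)}$ nodes, and $Ds^2\le n^{2/3}$. So we can choose $r=\Theta(\log n)$ such that it has at most $n$ nodes and $W\le\sqrt n$. Lemma~\ref{lem:average} applies, because $\sum_ec_e\le W(W+1)$ and $\epsilon n\ge n^{2/3}$. Let $\bar x$ be the resulting vector, let $X$ be its cost, and write $\bar x_{v,a}$ for its value on $vv_a$.

Suppose that $T+D<(D-2)rs$. For each $v$ there are at least $3s$ labels $a\in B_H(v,rs)$. The domain of each of them contains $B_H(v,rs)$. So exchanging $a$ and $*$ is an automorphism of the part of the network that lies over this ball, and $\bar x_{v,a}=\bar x_{v,*}$. It follows that $\sum_v\bar x_{v,*}\le X/(3s)$.

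The total flow that all demands route through label $a$ is at most $\sum_{uv}\min(\bar x_{u,a},\bar x_{v,a})$, where $uv$ ranges over the edges in its domain. For $a\ne*$ this is at most $\sum_v\bar x_{v,a}$, as we see by rooting the tree and charging each edge to its child. For $a=*$ it is at most $\frac32\sum_v\bar x_{v,*}$. Therefore
\[
\frac{3s}{3s-1}\,W\le\Big(1+\frac1{6s}\Big)X .
\]
This gives $X\ge(1+\frac1{6s})W\ge(1+2\epsilon)W$, a contradiction. Hence $T\ge(D-2)rs-D=\Omega((D/\epsilon)\log n)$.
\end{proof}

\begin{remark}\label{rem:max}
For the maximum degree objective, a standard argument gives $\Omega(\log n)$ with $D=2$ and $\Delta=8$; compare~\cite{FKMS08}. Replace each edge $uv$ of a graph $H$ by two new nodes $s,t$ and a demand with allowed paths $s,u,t$ and $s,v,t$. If $H$ is $4$-regular, some vertex of $H$ gets expected fractional degree at least $4(1-1/n)$. If $H$ also has girth $\Omega(\log n)$, the view of this vertex after $o(\log n)$ rounds also occurs when $H$ is a tree. For a tree, $\OPT\le2$. So ratio $3/2$ is impossible in $o(\log n)$ rounds.
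\end{remark}

\subsection{Dependence on the sparsity}

As in~\cite{KMW16}, we construct a set cover instance as a multigraph and then pass to a lift of high girth. Its matrix is built from a chain of orthogonal vectors that are revealed one at a time, in the spirit of oracle lower bounds for optimization~\cite{NY83,DK26}.

The difficulty is to keep the matrix nonnegative and the degrees small. We split the chain into blocks of $k$ steps. Within a block, the relevant \emph{sets} become rarer by a factor $Q$ in each step. From one block to the next, the relevant \emph{elements} become rarer by a factor $Q$, and the sets start afresh. This gives a unit of $k^2$ steps with degrees only $Q^{O(k)}$. We then connect $U=\Theta(1/\epsilon)$ units in series.

Fix integers $k\ge2$, $U\ge1$ and $Q\ge8k^2$. Let $N=Uk^2$, $\theta=4k/Q$ and $\rho=1+(k+1)\theta$.

\paragraph{Sets.}
There are disjoint ordered families $F_0,\dots,F_{Uk}$, each consisting of $Q^k$ sets. For $t=jk+i$ with $0\le i<k$, let $C_t^-$ consist of the first $Q^{k-i}$ sets of $F_j$, and let $C_t$ consist of the first $Q^{k-i-1}$. Let $h_t$ be the vector, indexed by sets, that equals $1$ on $C_t$, equals $-1/(Q-1)$ on $C_t^-\setminus C_t$, and is $0$ elsewhere. Its entries sum to zero.

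\paragraph{Elements.}
Put $t_u=uk^2$. For each unit $u\in\{0,\dots,U-1\}$ and each $t\in\{t_u,\dots,t_{u+1}\}$, there are $m_{u,t}=Q^{k-\lfloor(t-t_u)/k\rfloor}$ elements of \emph{type} $(u,t)$. Let $M_{u,t}=\sum_{t'\ge t}m_{u,t'}$ and $\kappa_{u,t}=M_{u,t+1}/m_{u,t}$. Thus $\kappa_{u,t}=0$ for the last type $t=t_{u+1}$. Define the vectors
\begin{align*}
\beta_u&=\theta\sum_{j=uk}^{(u+1)k}\one_{F_j}+\begin{cases}\one_{F_{uk}}-h_{t_u}&\text{if }u>0,\\0&\text{if }u=0,\end{cases}\\
a_{u,t}&=\beta_u+h_t+\kappa_{u,t}(h_t-h_{t+1}).
\end{align*}
The vector $a_{u,t}$ will be the constraint row of type $(u,t)$. The coefficients $\kappa$ are chosen so that the rows telescope:
\begin{equation}\label{eq:tail}
\sum_{t'\ge t}m_{u,t'}\,a_{u,t'}=M_{u,t}(\beta_u+h_t).
\end{equation}

\paragraph{Costs.}
The cost vector is
\begin{equation}\label{eq:cost}
c=\sum_{u=0}^{U-1}a_{u,t_{u+1}}-h_N=\theta\sum_{u=0}^{U-1}\sum_{j=uk}^{(u+1)k}\one_{F_j}+\sum_{u=1}^{U-1}\one_{F_{uk}} .
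\end{equation}
It is positive, and constant on each family.

\begin{lemma}\label{lem:nonneg}
Let $J=Q^k(Q-1)$. The entries of $Ja_{u,t}$ are integers between $0$ and $J(k+5)$.
\end{lemma}

\begin{proof}
Write $\kappa=\kappa_{u,t}$ and $i=t\bmod k$. A geometric sum gives $\kappa\le k-1-i+k/(Q-1)\le k$. Integrality and the upper bound now follow from the definitions.

Consider $v=(1+\kappa)h_t-\kappa h_{t+1}$. If $i<k-1$, then $h_{t+1}$ is supported on $C_t$, where $v\ge1$. The only negative entries of $v$ then equal $-(1+\kappa)/(Q-1)$. If $i=k-1$, the supports of $h_t$ and $h_{t+1}$ are disjoint, and the only other negative entries equal $-\kappa\ge-k/(Q-1)$. In both cases $v\ge-(k+1)/(Q-1)\ge-\theta$. Finally, $\beta_u\ge0$ everywhere and $\beta_u\ge\theta$ on the support of $v$.
\end{proof}

Let $H_0$ be the bipartite multigraph that joins each element of type $(u,t)$ to each set $S$ by $Ja_{u,t}(S)$ parallel edges. An element is adjacent to at most $(k+1)Q^k$ sets. A set is adjacent to at most two units, and so to at most $2(k^2+1)Q^k$ elements. Hence all degrees are at most $Q^{2k+3}$, whatever the value of $U$.

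Let $H$ be a finite lift of $H_0$ with girth greater than $2N$. To obtain one, take a finite group with one generator $g_e$ for each edge $e$ of $H_0$ and with no nontrivial relation of length at most $2N$. It exists because free groups are residually finite. For each edge $e$ from an element $i$ to a set $S$, and each group element $g$, join $(i,g)$ to $(S,gg_e)$. We regard $H$ as the incidence graph of a set cover instance, with costs inherited from $H_0$.

\begin{lemma}\label{lem:views}
All sets of $H$ that lie over the last family $F_{Uk}$ have isomorphic radius-$(N-1)$ neighborhoods, including costs.
\end{lemma}

\begin{proof}
For $\tau\ge0$, let $\mathcal A_\tau$ be the partition of the sets of $H_0$ generated by the families and by $C_0,\dots,C_\tau$. If $t\le\tau$, then $h_t$ is constant on each class of $\mathcal A_\tau$. If $t>\tau$, then the support of $h_t$ lies within one class, so $h_t$ sums to zero on each class. Let $\mathcal B_\tau$ be the partition of the elements according to the pair $(u,\min(t,\tau))$. We make two observations.

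First, two elements in the same class of $\mathcal B_{\tau+1}$ have equally many edges into each class of $\mathcal A_\tau$. Indeed, their rows differ by a combination of vectors $h_t$ with $t>\tau$.

Second, two sets in the same class of $\mathcal A_\tau$ have equally many edges into each class of $\mathcal B_\tau$. For a unit with $t_u\le\tau$, \eqref{eq:tail} expresses these counts through the vectors $\beta_u+h_t$ with $t\le\tau$, and these are constant on the classes of $\mathcal A_\tau$. A unit with $t_u>\tau$ is a single class and has $u>0$. Its count is given by $JM_{u,t_u}(\beta_u+h_{t_u})$, in which $h_{t_u}$ cancels.

The neighborhoods in question are trees. In a tree, the isomorphism type of a radius-$(\tau+1)$ neighborhood is determined by the label of its center and the multiset of radius-$\tau$ types of the center's neighbors. (This is the usual correspondence between color refinement and universal covers~\cite{Ang80}.) Costs are constant on families, and $\mathcal A_{\tau+1}$ refines $\mathcal A_\tau$. So, by induction on $\tau\le N-1$, the radius-$\tau$ type of a vertex of $H$ depends only on its class in $\mathcal A_\tau$ or $\mathcal B_\tau$. The family $F_{Uk}$ is a class of $\mathcal A_{N-1}$.
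\end{proof}

\begin{lemma}\label{lem:gap}
A fractional cover of $H$ that is constant on the sets over $F_{Uk}$ costs at least $\frac{U\rho}{U\rho-1}$ times the optimum.
\end{lemma}

\begin{proof}
Let $\mu$ be the number of vertices of $H$ over each vertex of $H_0$. Let $x^\circ$ be $1$ on the first set of every family and $0$ elsewhere. Then $\langle h_t,x^\circ\rangle=\langle\one_{F_j},x^\circ\rangle=1$ for all $t$ and $j$. Hence $\langle a_{u,t},x^\circ\rangle=\rho$ for every type, and $\langle c,x^\circ\rangle=U\rho-1$. So the lift of $x^\circ/(J\rho)$ is a fractional cover of cost $\mu(U\rho-1)/(J\rho)$.

Now take a cover as in the statement, and let $x(S)$ be its average over the sets that lie over $S$. Averaging the covering constraints gives $\langle a_{u,t},x\rangle\ge1/J$ for every type. Since $x$ is constant on $F_{Uk}$, we have $\langle h_N,x\rangle=0$. By \eqref{eq:cost}, the cover costs $\mu\langle c,x\rangle\ge\mu U/J$.
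\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
Let $Q=24k^2$, where $k$ is the largest integer with $Q^{2k+3}<\Lambda$. Then $k=\Theta(\log\Lambda/\log\log\Lambda)$ and $\rho\le4/3$. With $U=\max(1,\lfloor1/(4\epsilon)\rfloor)$, the ratio in Lemma~\ref{lem:gap} is at least $1+2\epsilon$.

Let $p=\lfloor(D-1)/2\rfloor\ge D/4$. Take two copies of $H$, and replace every edge by a zero-cost path of $p$ edges. Join the two copies of each set by an edge that has the cost of the set. The two copies of each element form a demand. Its allowed paths are the paths of length $2p+1$ through the sets that contain the element. This is a covering program equivalent to the set cover instance $H$. Its sparsity and maximum degree are at most $\Lambda$.

For $n$ large enough, Lemma~\ref{lem:average} applies with $W=\OPT$. If $T+D\le p(N-2)$, then by Lemma~\ref{lem:views} the vector $\bar x$ is constant over $F_{Uk}$. It costs less than $(1+2\epsilon)\OPT$, contrary to Lemma~\ref{lem:gap}. Hence $T=\Omega(DN)=\Omega(Dk^2/\epsilon)$.
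\end{proof}

\begin{remark}
This proof and Algorithm~\ref{alg:cover} apply equally when the network is the incidence graph itself. This gives the tight bound for fractional set cover stated in the abstract. With $U=1$, the ratio in Lemma~\ref{lem:gap} is at least $Q/(8k^2)$. Taking $Q$ polylogarithmic in $\Lambda$ shows that even a polylogarithmic approximation ratio needs $\Omega((\log\Lambda/\log\log\Lambda)^2)$ rounds.
\end{remark}

\section{Conclusion}

In terms of the number of nodes, the round complexity of distance-bounded network design convex programs is $\Theta((D/\epsilon)\log n)$ in the range of Theorem~\ref{thm:lower}(a), and neither randomness nor heavy computation helps. For linear objectives the dependence on $n$ can be removed, at the necessary price of a nearly quadratic dependence on $\log\Lambda$. For covering programs we determined this price up to a constant factor. For general linear objectives it lies between $(D/\epsilon)(\log\Lambda/\log\log\Lambda)^2$ and $(D^2/\epsilon)\log^2\Lambda$, and its exact value remains open.

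\end{document}
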